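\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,enumerate,parskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\title{On the Lyapunov exponent of a particle in a random field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a classical particle in the plane, moving in a weak, time independent, Gaussian random metric and magnetic field, has a positive Lyapunov exponent with high probability. The exponent is asymptotic to an explicit constant times $\eps^{2/3}$, where $\eps$ is the strength of the disorder, as predicted in the physics literature. The metric may be flat, and the magnetic field may be smaller than every power of $\eps$, but it may not vanish. The proof rests on an estimate, not restricted to weak disorder, for the difference between the mean exponent and its finite time approximations.

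\medskip \noindent {\bf AMS2020:} Primary 37D25, 37H15, 60K37, 60G60.
\end{abstract}

\section{Introduction}

The limit theorem of Kesten and Papanicolaou \cite{KP}, extended to the plane in \cite{DGL,KR}, describes a particle in a random force field of small strength $\eps$ up to times of order $\eps^{-2}$. Nearby trajectories begin to separate much sooner, at times of order $\eps^{-2/3}$ \cite{KW}. The motion is predicted to be chaotic, with a Lyapunov exponent of order $\eps^{2/3}$ \cite{AL,WT}.

The prediction treats the force as if it were renewed at every instant. But a Lyapunov exponent is a limit in infinite time, and in infinite time the particle may come back to every place it has been. The system is then a deterministic conservative flow with both focusing and defocusing regions. For such flows it is notoriously hard to show that expansion gained at one time is not lost later.

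In this article we prove the prediction in the presence of a magnetic field. Fix a large integer $m$ and a radial function $\varphi$ supported in the unit disc, with
\[C^{-1}(1+|\xi|)^{-m}\le|\widehat\varphi(\xi)|\le C(1+|\xi|)^{-m}.\]
An example is the kernel of $(1-\Delta)^{-m/2}$ multiplied by a smooth radial positive definite cutoff. We require $m$ to exceed an absolute constant, given by \eqref{eq:m}, which we have not optimized.

Let $V,B$ be the convolutions of $\varphi$ with two independent white noises on $\R^2$. They are isotropic Gaussian fields of class $C^{m-2}$, and we call their joint law $\P$. Take $\eps\in(0,1]$, $a\ge0$ and $b>0$ with $a^2+b^2=1$, and put $u=\eps aV$. With $v(\theta)=(\cos\theta,\sin\theta)$ and $\nu=v'$, the equations of motion are
\begin{equation}\label{eq:flow}
\dot x=v(\theta),\qquad \dot\theta=\kappa(x,\theta):=\langle\nabla u(x),\nu(\theta)\rangle+\eps bB(x).
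\end{equation}
These are magnetic geodesics of the metric $e^{2u}|dx|^2$, parametrized by Euclidean length. For $a=0$ they describe a charged particle in the random magnetic field $\eps B$.

Write a variation of a trajectory as $\delta x=\alpha v+j\nu$, $\delta\theta=\kappa\alpha+e^{-u}p$. Linearizing \eqref{eq:flow} gives $\dot\alpha=\kappa j$ and the Jacobi equation
\begin{equation}\label{eq:jacobi}
\frac{dj}{dt}=e^{-u}p,\qquad \frac{dp}{dt}=e^{u}qj,\qquad q=\langle\nabla_x\kappa,\nu\rangle-\kappa^2 .
\end{equation}
Let $A_t\in \mathrm{SL}(2,\R)$ be its fundamental matrix along the trajectory starting at $(0,0)$.

The flow preserves the volume $e^udx\,d\theta$, and $\P$ is invariant under Euclidean motions. Hence the fields seen from the particle are stationary under the probability $\Q$ proportional to $e^{u(0)}\P$. By Kingman's theorem the \emph{Lyapunov exponent}
\[\lambda=\lim_{t\to+\infty}\frac1t\log\|A_t\|\]
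exists almost surely. Subadditivity bounds its mean from above by finite time quantities. Our main estimate bounds it from below.

\begin{theoremalph}[see Theorem \ref{thm:finite}]\label{thm:A}
Let $T=\eps^{-2/3}$. For every integer $n\ge2$ with $n\ge\eps^{-1/3}$ and $b\ge\exp(-n^{1/3})$,
\[0\le\frac1n\E_\Q\log\|A_{nT}\|-T\,\E_\Q\lambda\le\frac{C}{(\log n)^2},\]
where $C$ depends only on $\varphi$.
\end{theoremalph}

We postpone the proof to Section \ref{sec:proof}. In Section \ref{sec:weak} we apply it to weak disorder. Set
\[f(y)=\int\varphi(s,y)\,ds,\qquad \sigma^2=\int a^2(f'')^2+b^2(f')^2,\qquad \gamma=\frac{6^{1/3}\sqrt\pi}{2\,\Gamma(1/6)}=0.289\ldots\]

\begin{theoremalph}[see Theorem \ref{thm:weak}]
If $\eps\to0$ with $b\ge\exp(-\eps^{-1/9})$, then $\lambda/(\sigma\eps)^{2/3}\to\gamma$ in probability. In particular $\P(\lambda>0)\to1$.
\end{theoremalph}

Section \ref{sec:cont} records a consequence which does not need $\eps$ to be small.

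\begin{theoremalph}[see Theorem \ref{thm:cont}]
The mean exponent $\E_\Q\lambda$ is a continuous function of $(\eps,b)\in(0,1]^2$.
\end{theoremalph}

As far as we know, positivity of $\lambda$ had not been proved for any weak, time independent Gaussian field. It is known for hard dispersing scatterers \cite{Si} and for specially shaped potentials \cite{DL}, where there is an invariant cone field. Blumenthal, Xue and Young \cite{BXY} treat maps without such cones, but with new noise at every step. Berger and Turaev \cite{BT} obtain positive exponents by specially constructed perturbations. For random metrics in the plane, LaGatta and Wehr \cite{LW} showed that typical geodesics are not minimizing.

The proof of Theorem \ref{thm:A} has three steps. First, if the particle visits a small disc only once, the randomness of $B$ in that disc prevents cancellation between the earlier and the later expansion. Second, the same randomness shows that a very close return must be preceded by many fairly close ones. Third, a piece of trajectory which is repeated many times has a short description, and therefore little expansion to lose.

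Perturbing along almost periodic orbits is in the spirit of Kaloshin and Hunt \cite{KH}. The third step combines the coding of repetitions, as in Ornstein and Weiss \cite{OW}, with Yomdin's reparametrization \cite{Yo}, used as by Newhouse \cite{Ne}. Deducing a rate of convergence and continuity from approximate additivity follows Goldstein and Schlag \cite{GS}.

We do not treat the case $b=0$. There the particle can retrace its own path backwards, and Lemma \ref{lem:geometry} fails.

\section{Application to weak disorder}\label{sec:weak}

\subsection{Scales and notation}

From now on time is measured in units of $T=\eps^{-2/3}$, and we say \emph{length} for the original parameter. We write $\Phi_t$ for the flow, $z_t=(x_t,\theta_t)$ for the trajectory, and $A(s,t)$ for the matrix of \eqref{eq:jacobi} from time $s$ to time $t$. The function
\[d(s,t)=\log\|A(s,t)\|\]
is symmetric, satisfies the triangle inequality, and is stationary under $\Q$.

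An integer $n$ is \emph{admissible} if it is as in Theorem \ref{thm:A}. Then $T\le n^2$. We put $L=\log n$ and assume that $n$ is large. Constants $c,C$ depend only on $\varphi$.

An event is \emph{negligible} if its probability is $O(n^{-k})$ for every $k$, uniformly in the parameters. The densities $d\Q/d\P$ and $d\P/d\Q$ have bounded moments of all orders, so this means the same for both measures. By \eqref{eq:jacobi} and stationarity, each moment of $d(0,n)$ is at most polynomial in $n$. Negligible events may therefore be ignored in expectations.

Restricting the white noises to the strips $[i,i+1)\times\R$ gives decompositions $V=\sum V_i$ and $B=\sum B_i$ into independent fields, with $V_i,B_i$ supported in $[i-1,i+2]\times\R$. By Gaussian concentration and a union bound, outside a negligible event:
\begin{itemize}
\item[(G1)] On the disc of radius $n^4$, the fields $V,B,V_i,B_i$ have $C^{m-2}$ norm at most $L^{3/4}$.
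\end{itemize}

\subsection{The ballistic regime}

Let $\mathcal F_i$ be generated by $(V_k,B_k)_{k<i}$. Let $I(l)$ be the integral of $e^uq$ along the initial piece of trajectory of length $l$.

\begin{lemma}\label{lem:ballistic}
Suppose $\eps\le L^{-15}$. Under $\P$ there are standard Gaussians $g_1,g_2,\ldots$, with $g_i$ measurable for $\mathcal F_{i+1}$ and independent of $\mathcal F_i$, such that outside a negligible event
\[I(l)=\eps\sigma\sum_{1\le i\le l}g_i+O(\eps L^3)\qquad(0\le l\le2/\eps).\]
\end{lemma}

\begin{proof}
The trajectory up to its first visit to abscissa $i-1$ is $\mathcal F_i$-measurable. If it arrives there with angle $\vartheta_i\in[-1,1]$, let $\mathcal L_i$ be its tangent line at that point. Otherwise let $\mathcal L_i$ be the horizontal axis and $\vartheta_i=0$. With $\nu$ the normal to $\mathcal L_i$, put
\[\xi_i=\int_{\mathcal L_i}(a\partial_\nu^2V_i+b\partial_\nu B_i),\qquad \xi_i'=\int_{\mathcal L_i}(a\partial_\nu V_i+bB_i).\]
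Given $\mathcal F_i$ these are centered Gaussians, with variances $\sigma^2/\cos\vartheta_i$ and $O(1)$. Set $g_i=\xi_i\sqrt{\cos\vartheta_i}/\sigma$. Outside a negligible event (G1) holds, and for $k\le3/\eps$ one has $|g_k|\le L$ and $|\sum_{1\le i\le k}\xi'_i|\le L\eps^{-1/2}$.

As long as $|\theta|\le1/2$ the trajectory is a graph. Over the support of $(V_i,B_i)$ it is within $C\eps L$ of $\mathcal L_i$ in the $C^1$ norm. So if $X$ is the abscissa at length $l$,
\[\theta=\eps\sum_{1\le i\le X}\xi_i'+O(\eps L+\eps^2L^2l),\qquad I(l)=\eps\sum_{1\le i\le X}\xi_i+O(\eps L+\eps^2L^2l).\]
The first formula shows that $|\theta|\le CL\eps^{1/2}$ up to length $2/\eps$. Hence $X=l+O(L^2)$ and $\xi_i=\sigma g_i+O(\eps L^3)$. Substituting in the second formula gives the result.
\end{proof}

Let $\widetilde A(s,t)$ be the matrix $A(s,t)$ in the coordinates $(j,Tp)$. Fix $s$ and put $h(t)=T(I(Tt)-I(Ts))$. Then $\tilde p=Tp-hj$ satisfies
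\begin{equation}\label{eq:rescaled}
\frac{d}{dt}\begin{pmatrix}j\\ \tilde p\end{pmatrix}=e^{-u}\begin{pmatrix}h&1\\-h^2&-h\end{pmatrix}\begin{pmatrix}j\\ \tilde p\end{pmatrix}.
\end{equation}
Thus $\widetilde A(s,s+k)$ depends continuously on $(h,u)$ in the uniform norm. When $|u|\le1$, the logarithm of its norm is at most $Ck(1+\sup h^2)$. Since $\eps T^{3/2}=1$, Lemma \ref{lem:ballistic} gives
\begin{equation}\label{eq:h}
h(t)=\sigma T^{-1/2}\sum_{Ts<i\le Tt}g_i+O(\eps^{1/3}L^3)\qquad(0\le s\le t\le2\eps^{-1/3}).
\end{equation}

\begin{lemma}\label{lem:apriori}
Put $\Lambda=L^{12}$. For all $\eps\in(0,1]$, outside a negligible event:
\begin{itemize}
\item[\rm(G2)] $d(s,t)\le\Lambda(1+|t-s|)$ for all $s,t\in[-3n,3n]$.
\end{itemize}
\end{lemma}

\begin{proof}
By stationarity it suffices to show that $d(s,t)\le\Lambda/2$ on $[0,1]$. If $\eps\le L^{-15}$, then \eqref{eq:h} gives $|h|\le CL$ outside a negligible event, so $d(s,t)\le CL^2+\log T$. Otherwise $T<L^{10}$, and Gronwall's inequality for \eqref{eq:flow} gives $d(s,t)\le CL^{11}$ on (G1).
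\end{proof}

\subsection{Asymptotics of the exponent}

Let $\Pi_k$ be the matrix obtained in place of $\widetilde A(0,k)$ when $u=0$ and $h$ is $\sigma$ times a Brownian motion. It is the transfer matrix at zero energy for a white noise potential, and its Lyapunov exponent is $\gamma\sigma^{2/3}$ \cite{DG}.

The matrix $\Pi_k$ is a product of $k$ i.i.d.\ matrices. Their support contains the transfer matrices of all continuous potentials, so it preserves no finite union of lines. By Furstenberg's theorem \cite[Part A, Chapter III]{BL},
\begin{equation}\label{eq:furstenberg}
\lim_{k\to\infty}\frac1k\inf_{|w|=1}\E\log|\Pi_kw|=\lim_{k\to\infty}\frac1k\E\log\|\Pi_k\|=\gamma\sigma^{2/3}.
\end{equation}
We use the infimum to bound an increment in an unknown direction which depends only on the past. See \cite{CLP} for this technique in the setting of general stationary distances.

\begin{theorem}[The exponent at weak disorder]\label{thm:weak}
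If $\eps\to0$ with $b\ge\exp(-\eps^{-1/9})$, then $\E_\Q|T\lambda-\gamma\sigma^{2/3}|\to0$.
\end{theorem}

\begin{proof}
We may assume that $\sigma$ converges; its limit is positive. Take $n=\lceil\eps^{-1/3}\rceil$, which is admissible. We first show that $d(0,n)/n-\gamma\sigma^{2/3}\to0$ in $L^1(\P)$.

Fix $k$, and let $X_i=\widetilde A(ik,(i+1)k)$ for $(i+1)k\le n$. Let $X_i'$ be the matrix obtained from \eqref{eq:rescaled} with $u=0$ and with $h$ the linear interpolation of the sum in \eqref{eq:h}, omitting its first three terms. The $X_i'$ are independent and converge in law to $\Pi_k$. Up to length $l$ the trajectory sees only the strips of index less than $l+1$, so $X_i'$ is independent of $\widetilde A(0,ik)$.

The variables $\log\|X_i\|$ and $\log\|X_i'\|$ are bounded in $L^2$. By continuity in \eqref{eq:rescaled}, $\E\log\|X_i(X_i')^{-1}\|\to0$ uniformly in $i$. Following one vector and conditioning on it at the start of each block, we get
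\[\liminf\frac1n\E\log\|\widetilde A(0,n)\|\ge\frac1k\inf_{|w|=1}\E\log|\Pi_kw|.\]
On the other hand $\frac1n\log\|\widetilde A(0,n)\|$ is at most $\frac1n\sum\log\|X_i'\|$ plus a term tending to $0$ in $L^1$. This bound converges in $L^1$ to $\frac1k\E\log\|\Pi_k\|$. Since $\log T=o(n)$, the claim follows from \eqref{eq:furstenberg} on letting $k\to\infty$. As $d(0,n)/n$ is bounded in $L^2(\P)$, the convergence also holds in $L^1(\Q)$.

By subadditivity, $T\lambda$ is at most the conditional expectation of $d(0,n)/n$ given the invariant $\sigma$-algebra. Hence $\E_\Q(T\lambda-\gamma\sigma^{2/3})_+\to0$. By Theorem \ref{thm:A}, $\E_\Q(T\lambda-\gamma\sigma^{2/3})\to0$. Together these prove the theorem.
\end{proof}

\section{Application to continuity of the exponent}\label{sec:cont}

\begin{theorem}[Continuity of the mean exponent]\label{thm:cont}
The function $(\eps,b)\mapsto\E_\Q\lambda$ is continuous on $(0,1]^2$.
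\end{theorem}

\begin{proof}
For fixed $n$, the function $\E_\Q d(0,n)/n$ is continuous, by continuous dependence of solutions on parameters and uniform integrability. By Theorem \ref{thm:A} it converges to $T\,\E_\Q\lambda$ uniformly on compact sets.
\end{proof}

\begin{question}
Does Theorem \ref{thm:A} hold for $b=0$?
\end{question}

A positive answer would extend Theorems \ref{thm:weak} and \ref{thm:cont} to geodesic flows, with the same proofs.

\section{Proof of the finite time estimate}\label{sec:proof}

\subsection{Preliminaries}

\subsubsection{Returns and fresh times}

Put $\tau=n^{-3}$ and $H=[-1,n+1]$. A time $t$ is an \emph{$r$-return} of $w$ if $|t-w|\ge\tau$ and $|z_t-z_w|\le r$. A time $w$ is \emph{$\rho$-fresh} in an interval $I$ if $|x_t-x_w|>4\rho$ for all $t\in I$ with $|t-w|\ge\tau$. Returns refer to phase space, and freshness to position only.

On (G1) the trajectory has curvature at most $L$, and time $\tau$ corresponds to a length between $n^{-3}$ and $n^{-1}$. So during time $10\tau$ the trajectory is almost straight and the flow is $2$-Lipschitz. In particular, if $r\le n^{-4}$, every $r$-return of $w$ is more than $10\tau$ away from $w$.

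Since $B(0)$ has a bounded density and $\eps b\ge n^{-3}\exp(-n^{1/3})$, outside a negligible event:
\begin{itemize}
\item[(G3)] $\eps b|B(x_w)|\ge e^{-\sqrt n/2}$ for all $w\in\tau\Z\cap[-3n,3n]$.
\end{itemize}

When we shift the origin of time by at most $3n$, the bounds on $V,B$ in (G1) persist on the disc of radius $n^4/2$. This is all we use of (G1) in this section.

\subsubsection{Nearby trajectories}

\begin{lemma}\label{lem:tube}
Assume {\rm(G1)}. Let $I\subset[-3n,3n]$ be an interval, let $G\ge L$, and suppose $d(s,t)\le G$ for all $s,t\in I$. Then for $s,t\in I$, on the ball of radius $e^{-CG}$ about $z_s$, one has $\|D\Phi_{t-s}\|\le n^Ce^G$, and the derivatives of $\Phi_{t-s}$ of order at most $m-3$ are bounded by $e^{CG}$.
\end{lemma}

\begin{proof}
By \eqref{eq:jacobi} and $\dot\alpha=\kappa j$, the derivative of the flow along the trajectory between any two times of $I$ is at most $\mu=n^Ce^G$. The vector field has $C^{m-3}$ norm at most $n^C$. By variation of constants, the largest deviation $\Delta$ of a trajectory starting at distance $\Delta_0$ satisfies $\Delta\le\mu\Delta_0+n^C\mu\Delta^2$. If $\Delta_0\le e^{-CG}$, continuity in time gives $\Delta\le2\mu\Delta_0$.

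The same formula then bounds the first derivatives along the new trajectory by $2\mu$. Each higher derivative solves the linearized equation with a source which is polynomial in the lower ones, and the last claim follows by induction.
\end{proof}

\subsection{Fresh times}

\subsubsection{Resampling the field}

\begin{lemma}\label{lem:resample}
Let $e^{-7n}\le\rho\le e^{-\sqrt n}$ and $\delta=\rho^{4m}$. For fixed times $s,w$, the $\Q$-probability that {\rm(G1)} holds together with either one of the following is at most $\rho^3$.
\begin{enumerate}[\rm(a)]
\item We have $-2\le s\le w$, and for some $t\in[w+\tau,n+1]$ the time $w$ is $\rho$-fresh in $[s,t]$ and $|z_t-z_s|\le\delta$.
\item We have $0\le w\le n$, the time $w$ is $\rho$-fresh in $[0,n+1]$, and
\[d(0,n)<d(0,w)+d(w,n)+\log\delta.\]
\end{enumerate}
\end{lemma}

\begin{proof}
By stationarity we may place the particle at $(0,0)$ at time $w$. On (G1) we have $d\Q/d\P\le n$, so we work under $\P$.

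\emph{Three random parameters.} Give the square $S=[\rho,3\rho]\times[-\rho,\rho]$ rescaled coordinates $(X,Y)\in[-1,1]^2$. Let $\chi\ge0$ be smooth, even, supported in $(-1,1)$ and equal to $1$ near $0$. Put
\[(h_1,h_2,h_3)=\chi(X)\chi(Y)\,(1,X,Y).\]
The Cameron--Martin norm of $B$ is equivalent to the $H^m$ Sobolev norm. So the Gram matrix of the functions $\rho^{m-1}h_i$ has eigenvalues in $[c,C]$. Therefore
\[B=B^0+\rho^{m-1}\sum_i\omega_ih_i,\]
where $\omega$ is a centered Gaussian vector, independent of $(V,B^0)$, whose covariance has eigenvalues in $[c,C]$.

We discard the event $|\omega|>n$, of probability at most $e^{-cn^2}$, and condition on $(V,B^0)$. We may assume that these fields satisfy (G1) up to a factor $2$.

\emph{The passage through $S$.} Put $\eta=\eps b\rho^m$. Inside $S$ the equations are
\[\frac{dY}{dX}=\tan\theta,\qquad\frac{d\theta}{dX}=\frac{\rho\kappa^0+\eta\sum\omega_ih_i}{\cos\theta},\]
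where $\kappa^0$ is computed from $(V,B^0)$. The $C^2$ norm of $\rho\kappa^0$ and the entry values of $Y,\theta$ are $O(\rho L)$.

Fix a nonzero variation $(\delta Y,\delta\theta)$ at $X=-1$, not depending on $\omega$. Let $\zeta=(Y,\theta)$ be the exit point at $X=1$, and let $\psi\in\R/\pi\Z$ be the direction of the variation there. Linearizing at $Y=\theta=0$ shows that, uniformly in $|\omega|\le n$,
\[\frac1\eta\frac{\partial(Y,\theta,\psi)}{\partial\omega}=\begin{pmatrix}\int\chi&-\int X^2\chi&0\\ \int\chi&0&0\\0&0&c_0\end{pmatrix}+o(1),\qquad c_0=\frac{\int\chi y^2}{y(1)^2+y'(1)^2}.\]
Here $y$ is the affine function with initial data $(\delta Y,\delta\theta)$, so $c\le c_0\le C$.

It follows that $\omega\mapsto(\zeta,\psi)$ is injective on the ball $|\omega|\le n$, with Jacobian at least $c\eta^3$ in absolute value. Hence $(\zeta,\psi)$ takes values in a bounded set and has density at most $C\eta^{-3}\le\rho^{-3m-3}$.

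In both events the relevant part of the trajectory crosses $S$ only once. Before and after this passage it is a trajectory for $(V,B^0)$.

\emph{Event {\rm(a)}.} The point $z_s$ equals a point $z^*$ determined by $(V,B^0)$, and the $(V,B^0)$-orbit of $\zeta$ comes within $\delta$ of $z^*$ before time $2n$. Such an orbit lies in the $2\delta$-ball at one of $n^C/\delta$ equally spaced times. By invariance of volume, the points with this property have volume at most $n^C\delta^2$.

Flowing backwards from the exit side for length $\rho$, we see that the possible values of $\zeta$ have area at most $n^C\delta^2\rho^{-2}$. So the probability is at most $\delta^2\rho^{-3m-6}\le\rho^4$.

\emph{Event {\rm(b)}.} The matrix $A(0,w)$ is determined by $(V,B^0)$. As the variation take the image of its most expanded direction. Let $A^\zeta$ be the Jacobi matrix for time $n-w$ along the $(V,B^0)$-orbit of $\zeta$. It differs from $A(w,n)$ by factors of norm at most $n$ at the two ends.

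So in event (b), the unit vector in the coordinates $(j,p)$ which corresponds to $\psi$ is sent by $A^\zeta$ to a vector of norm at most $n^C\delta\|A^\zeta\|$. The change of coordinates depends only on $\zeta$ and has condition number at most $\rho^{-2}$. For each $\zeta$ this confines $\psi$ to a set of measure at most $\delta\rho^{-3}$. The probability is at most $C\delta\rho^{-3m-6}\le\rho^4$.
\end{proof}

\subsubsection{Existence of fresh times}

\begin{lemma}\label{lem:geometry}
Assume {\rm(G1)} and {\rm(G3)}. Let $r\le e^{-\sqrt n}$ and $\rho=r^6$. If $w\in\tau\Z\cap[-2,n+1]$ has no $r$-return in an interval $I\subset[-2,n+1]$, then some $w'\in(\rho/T)\Z\cap[w,w+r^2/T]$ is $\rho$-fresh in $I$.
\end{lemma}

\begin{proof}
Place $z_w$ at $(0,0)$, and consider the arc of length $r^2$ which starts there. By the curvature bound, the trajectory makes at most $n^C$ other passages through the disc of radius $2r^2$ during $I$. Along each of them $|\theta|\ge r/2$. We estimate the length of the part of our arc which lies within $6\rho$ of one passage.

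If the passage has $|\theta-\pi|\ge r/2$, the two arcs make an angle at least $r/4$, and this length is at most $C\rho/r$.

Otherwise both arcs are almost horizontal graphs, traversed in opposite directions. Their second derivatives, which equal $\kappa/\cos^3\theta$, are $\partial_2u(0)\pm\eps bB(0)+O(Lr)$. By (G3) these differ by at least $\sqrt r$. So the length is at most $C(\rho/\sqrt r)^{1/2}=Cr^{11/4}$.

The total length removed is at most $n^Cr^{11/4}<r^2/2$. A grid time within length $\rho$ of a remaining point is $\rho$-fresh.
\end{proof}

Put $K=25m$ and $r_0=\exp(-\lceil n/L^3\rceil)$.

\begin{proposition}\label{prop:fresh}
Outside a negligible event the following hold.
\begin{enumerate}[\rm(i)]
\item Let $e^{-n}\le r\le e^{-\sqrt n}$ and let $s<t$ be in $H$. If $t$ is an $r^K$-return of $s$, then $s$ has an $r$-return in $[s+\tau,t-\tau]$.
\item If an integer $w\in[0,n/2]$ has no $r_0$-return in $H$, then
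\[d(0,n)\ge d(0,w)+d(w,n)-Cn/L^3.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (G1) and (G3). Exclude the events of Lemma \ref{lem:resample} for all $\rho$ in its range with $\log\rho\in\Z$, all $s\in\tau\Z$ and all $w\in(\rho/T)\Z$. Their total probability is at most $\sum_\rho n^C\rho^2$, which is negligible.

For (ii), apply Lemma \ref{lem:geometry} with $r=r_0$ and use the failure of event (b). Moving from $w$ to $w'$ changes each distance by $O(L)$.

For (i), choose $r'\in[r/6,r/2]$ with $\log r'\in\Z$, and put $\rho=(r')^6$. Choose $s'\in\tau\Z\cap(s-2\tau,s-\tau]$, and set $w=s'+\tau$ and $t'=t-(s-s')$. Then $t'\ge w+2\tau$ and $|z_{t'}-z_{s'}|\le2r^K\le\rho^{4m}$.

If $w$ had no $r'$-return in $[s',t']$, Lemma \ref{lem:geometry} would produce an instance of event (a). So it has one, say $t''$, and necessarily $t''>w+10\tau$. Then $t''+s-w$ lies in $[s+\tau,t-\tau]$ and is a $2r'$-return of $s$.
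\end{proof}

\subsection{Recurrent intervals}

Call an interval $I\subset[0,n]$ with integer endpoints \emph{recurrent} if every integer in $I$ has an $r_0$-return in $H$. We will show that there is little expansion along such an interval. Put $\beta=\lceil\log_2(2K)\rceil$. Our standing assumption on $m$ is
\begin{equation}\label{eq:m}
m-3\ge(2\beta+4)^{32},
\end{equation}
which holds for all large $m$ because $\beta=O(\log m)$.

In the next two lemmas $M$ and $\ell$ are integers with
\begin{equation}\label{eq:Ml}
M\ge L^{20},\qquad\sqrt n\le\ell\le n/M^{\beta+2}.
\end{equation}

\subsubsection{One return forces many}

\begin{lemma}\label{lem:many}
Assume {\rm(G1)}, {\rm(G2)} and Proposition \ref{prop:fresh}{\rm(i)}. If $w\in[0,n]$ has an $r_0$-return in $H$, then there are $M$ times $t\in[-1,3n/2]$, pairwise more than $\ell$ apart, with $|z_t-z_w|\le e^{-L\Lambda\ell}$.
\end{lemma}

\begin{proof}
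Define $r_{k+1}=r_k^{1/(2K)}$. For $k\le\lceil\log_2M\rceil$, \eqref{eq:Ml} gives
\begin{equation}\label{eq:rk}
\log(1/r_k)\ge\frac{n}{L^3(2M)^\beta}\ge L^4\Lambda M\ell .
\end{equation}
For these $k$ we claim that there are $2^k+1$ times in $H$, pairwise at least $\tau$ apart, at which the particle is within $r_k$ of $z_w$. For $k=0$ this is the hypothesis. Two consecutive such points are at distance at most $2r_k\le(r_{k+1}/2)^K$. So Proposition \ref{prop:fresh}(i) inserts between them a time at which the particle is within $r_{k+1}/2+r_k\le r_{k+1}$ of $z_w$. The claim follows by induction.

Take $k=\lceil\log_2M\rceil$. If the times are more than $\ell$ apart, we are done. Otherwise two of them are $t$ and $t+h$ with $\tau\le h\le\ell$. By (G2), Lemma \ref{lem:tube} and \eqref{eq:rk},
\[|z_{s+h}-z_s|\le\sqrt{r_k}\qquad(t\le s\le t+2M\ell).\]
Hence all points $z_{t+ih}$ with $0\le ih\le2M\ell$ are within $n^C\sqrt{r_k}$ of $z_w$. Among these times one can choose $M$ which are more than $\ell$ apart.
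\end{proof}

\subsubsection{Counting trajectories}

\begin{lemma}\label{lem:count}
Outside a negligible event the following holds for all $M,\ell$ as in \eqref{eq:Ml} and all integers $G\in[L,3\Lambda\ell]$. Let $I=[s,s+N\ell]$ be recurrent, and suppose $d(t,t')\le G$ whenever $t,t'\in I$ and $|t-t'|\le\ell$. Then
\[d(s,s+N\ell)\le\frac{NG}{m-3}+C\Big(NL+\frac{\Lambda n}{M}\Big).\]
\end{lemma}

\begin{proof}
There are at most $n^C$ choices of $M,\ell,G,s,N$, so we fix them and shift $s$ to $0$. Given $W>0$, let $\mathcal B$ be the event that the following hold:
\begin{itemize}
\item the shifted versions of (G1) and (G2), and the assumed bound by $G$;
\item the shifted conclusion of Lemma \ref{lem:many} at each of the times $0,\ell,\ldots,N\ell$;
\item $d(0,N\ell)\ge W$.
\end{itemize}
By Euclidean invariance, we may choose the initial condition uniformly in $[0,1]^2\times(\R/2\pi\Z)$ without changing $\P(\mathcal B)$. So we fix the fields and bound the volume of the set of initial conditions in $\mathcal B$.

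Put $R=e^{-C_1\Lambda\ell}$, with $C_1$ a large constant. By (G2) and Lemma \ref{lem:tube}, for $|h|\le\ell$ the map $\Phi_h$ is $R^{-1}$-Lipschitz on the ball of radius $R$ about each $z_{i\ell}$.

\emph{The code.} Going through $i=0,\ldots,N$ in order, call $i$ \emph{new} unless
\begin{equation}\label{eq:old}
|z_{i\ell}-z_{i'\ell+h}|\le R^5\quad\text{for some new }i'<i\text{ and some }|h|\le\ell.
\end{equation}
Let $i'<i$ be new, and let $t',t$ be times given by Lemma \ref{lem:many} for $i'\ell,i\ell$. The corresponding distances are at most $R^{10}$. If $|t-t'|\le\ell$, applying $\Phi_{t-t'}$ would give \eqref{eq:old}. So all the times attached to new indices are more than $\ell$ apart, and there are at most $3n/(M\ell)$ new indices.

For a new index, record the cell of an $R^5$-grid which contains $z_{i\ell}$; there are at most $R^{-16}$ choices. For any other index, record $i'$ and $\lfloor h/\tau\rfloor$; there are at most $n^C$ choices. The number of codes is therefore at most
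\[\exp\big(C(NL+\Lambda n/M)\big).\]
Suppose that $z$ and $z'$ have the same code. By \eqref{eq:old} and the Lipschitz bound, for every $i$ the trajectory of $z'$ passes within $R^3$ of $z_{i\ell}$, at a time within $\tau$ of $i\ell$.

\emph{The volume of one code.} Choose one point $z\in\mathcal B$ with this code. Consider the transversals
\[\Sigma_i=\{(x_{i\ell}+Ry_1\nu(\theta_{i\ell}),\ \theta_{i\ell}+Ry_2)\}\]
with coordinates $y$, and the Poincar\'e maps $F_i:\Sigma_i\to\Sigma_{i+1}$ along the trajectory of $z$.

Apply Lemma \ref{lem:tube}, now with the bound $G$, and the implicit function theorem. The map $F_i$ is defined for $|y|\le3$ and satisfies $\|DF_i\|\le\mu:=n^Ce^G$. Its derivatives of orders $2,\ldots,m-3$ are at most $Re^{CG}\le1$.

Every $z'\in\mathcal B$ with this code crosses each $\Sigma_i$ in the unit disc, within time $2\tau$ of $i\ell$. Such a crossing is unique, since the trajectory is almost straight during time $10\tau$. So consecutive crossings are related by the maps $F_i$.

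At the first crossing, the derivative of $F_{N-1}\circ\cdots\circ F_0$ equals the Jacobi matrix of $z'$, up to factors of norm at most $n^C$ at the two ends. Its norm is thus at least $n^{-C}e^W$. By Lemma \ref{lem:yomdin} of the appendix, these points $z'$ have volume at most
\[n^Ce^{-W}\big(C\mu^{1/(m-3)}\big)^N.\]

Summing over codes gives
\[\P(\mathcal B)\le\exp\Big(\frac{NG}{m-3}+C\Big(NL+\frac{\Lambda n}M\Big)-W\Big).\]
Since $\Lambda n/M\ge L^2$, this is negligible when $W$ is the bound in the statement, with a large enough constant.
\end{proof}

\subsubsection{Iteration}

\begin{proposition}\label{prop:recurrent}
Outside a negligible event, $d(s,t)\le n/L^3$ whenever $s,t$ lie in a common recurrent interval.
\end{proposition}

\begin{proof}
Put $N_0=\lceil L^{20}\rceil$, $N_{k+1}=N_k^{2\beta+4}$ and $\ell_k=\lfloor n/N_k\rfloor$. Let $J$ be the last index with $N_J\le n^{1/3}$. For large $n$ we have $(2\beta+4)^J\ge\sqrt L$, and so $(m-3)^J\ge L^{16}$ by \eqref{eq:m}.

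Let $G_k$ be the supremum of $d(s,t)$ over pairs in a common recurrent interval with $|s-t|\le\ell_k$. For $k<J$, apply Lemma \ref{lem:count} with $M=N_k^2$, $\ell=\ell_{k+1}$ and $G=\lceil G_{k+1}+L\rceil$. The two pieces left over at the ends of $[s,t]$ contribute at most $C\Lambda\ell_{k+1}$ by (G2). We obtain
\[\frac{G_k}{\ell_k}\le\frac1{m-3}\,\frac{G_{k+1}}{\ell_{k+1}}+\frac{CL}{\ell_{k+1}}+\frac{C\Lambda}{N_k}\le\frac1{m-3}\,\frac{G_{k+1}}{\ell_{k+1}}+\frac C{L^8}.\]
Since $G_J/\ell_J\le2\Lambda$, it follows that $G_0/\ell_0\le2\Lambda L^{-16}+CL^{-8}\le3L^{-4}$. Cutting $[s,t]$ into pieces of duration at most $\ell_0$ finishes the proof.
\end{proof}

\subsection{Statement and proof}

\begin{theorem}[Finite time estimate]\label{thm:finite}
For even admissible $n$, outside a negligible event,
\[d(0,n)\ge d(0,n/2)+d(n/2,n)-\frac{Cn}{(\log n)^3}.\]
Consequently, for every admissible $n$,
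\[0\le\frac1n\E_\Q d(0,n)-T\,\E_\Q\lambda\le\frac C{(\log n)^2}.\]
\end{theorem}

\begin{proof}
Let $w$ be the largest integer in $[0,n/2]$ with no $r_0$-return in $H$, or $w=0$ if there is none. The interval $[w+1,n/2]$ is empty or recurrent. So $d(w,n/2)\le n/L^3+2\Lambda$, by Proposition \ref{prop:recurrent} and (G2).

The inequality of Proposition \ref{prop:fresh}(ii) holds at $w$, being trivial when $w=0$. Hence
\[d(0,n)\ge d(0,w)+d(w,n)-\frac{Cn}{L^3}\ge d(0,n/2)+d(n/2,n)-2d(w,n/2)-\frac{Cn}{L^3}.\]
This is the first claim.

Put $E_n=\E_\Q d(0,n)/n$. Taking expectations gives $0\le E_n-E_{2n}\le C/(\log2n)^3$. Every multiple of an admissible integer is admissible, and $E_{2^kn}\to T\,\E_\Q\lambda$ by Kingman's theorem. Summing over $k$ proves the second claim for large $n$. For bounded $n$, admissibility bounds $T$ as well, and it suffices to increase $C$.
\end{proof}

\appendix

\section{Expansion inside a tube}

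The following is the one dimensional case of Yomdin's argument \cite{Yo}.

\begin{lemma}\label{lem:yomdin}
Let $k\ge2$ and $\mu\ge1$. Let $F_0,\ldots,F_{N-1}$ be $C^k$ maps from the disc $\{|y|\le3\}$ to $\R^2$, whose derivatives of orders $1,\ldots,k$ are bounded by $\mu$. Let $U$ be the set of points which lie in the unit disc together with their $N$ successive images. Then
\[\int_U\|D(F_{N-1}\circ\cdots\circ F_0)\|\,dy\le C\big(C\mu^{1/k}\big)^N,\]
where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Call a curve $c:[0,1]\to\{|y|\le3\}$ \emph{small} if its derivatives of orders $1,\ldots,k$ are bounded by $1$. For such a curve, we claim that $\{|F_i\circ c|\le1\}$ is covered by at most $C\mu^{1/k}$ intervals on each of which $F_i\circ c$, affinely reparametrized, is small.

By the chain rule the $k$-th derivative of $F_i\circ c$ is at most $C\mu$. After cutting $[0,1]$ into $C\mu^{1/k}$ equal parts and reparametrizing, it is at most $1$. On each part the curve is then within $1$, in the $C^k$ norm, of a polynomial $P$ of degree less than $k$.

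The set $\{|P|\le2\}$ contains the points we need and consists of at most $k$ intervals. Reparametrize each by $[0,1]$. There the curve takes values in $\{|y|\le3\}$. Its derivatives are bounded by $C$, because all norms on polynomials of degree less than $k$ are equivalent. A further subdivision into $C$ parts proves the claim.

Apply the claim $N$ times, starting from a horizontal or vertical chord of the unit disc. The image of the part of the chord in $U$ has length at most $C(C\mu^{1/k})^N$, counted with multiplicity. Integrating over the two families of chords proves the lemma.
\end{proof}

\end{document}
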